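\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\area}{\operatorname{area}}

\begin{document}

\title{Anosov Flows and Compact Energy Levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $n\geq3$ no closed hypersurface in $\R^{2n}$ has an Anosov characteristic flow. The same holds in every uniruled symplectic manifold of dimension at least six. The hypersurface is not assumed to be stable or of contact type. The main step is a compactness theorem for holomorphic curves in which the bound on the Hofer energy is deduced from hyperbolicity.
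\end{abstract}

\maketitle

\section{Introduction}

A basic problem in Hamiltonian dynamics is to decide which flows occur on compact regular energy levels in $\R^{2n}$; see Herman's list of problems \cite{Her}. Up to a time change, the flow on such a level $\Sigma$ depends only on $\Sigma$, and is called its \emph{characteristic flow}. We consider the following question, discussed by Beiner in \cite{Be}: \emph{can the characteristic flow of a smooth closed hypersurface in $\R^{2n}$ be Anosov?}

For $n=2$ it can. Beiner, who studies this case using embedded contact homology, gives examples in every symplectic four-manifold. One may take, for instance, the boundary of a Weinstein neighbourhood of one of Givental's non-orientable Lagrangian surfaces of negative Euler characteristic \cite{Gi}. Our main result answers the question in all remaining dimensions.

\begin{thm}\label{thm:main}
If $n\geq3$, then no smooth closed hypersurface in $\R^{2n}$ has an Anosov characteristic flow.
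\end{thm}

\begin{rem}
The closest earlier result is the theorem of Viterbo and Eliashberg \cite[Theorem 1.7.5]{EGH}, which excludes negatively curved Lagrangian submanifolds from uniruled manifolds of dimension at least six. Its proof stretches the neck and counts indices. That argument carries over to Anosov hypersurfaces which are of contact type or stable, and we claim no novelty in those cases. For other obstructions in the contact case see \cite{MP}. However, Anosov hypersurfaces need not be stable \cite{CFP}. Without stability the compactness theorem of symplectic field theory \cite{BEHWZ,CM} does not apply, and the \emph{feral} curves of Fish and Hofer \cite{FH} can appear. To our knowledge the question was open for such hypersurfaces.
\end{rem}

We call a closed symplectic manifold $(W,\Omega)$ \emph{uniruled} if there is $A>0$ such that, for every tame almost complex structure, every point of $W$ lies on a non-constant holomorphic sphere of area at most $A$.

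\begin{thm}\label{thm:uniruled}
A uniruled symplectic manifold of dimension $2n\geq6$ contains no closed cooriented hypersurface with Anosov characteristic flow.
\end{thm}

\begin{example}
By Gromov's theorem on lines \cite{Gr,MS}, $\mathbb{C}P^n$ is uniruled. Every bounded subset of $\R^{2n}$ embeds symplectically in a rescaled $\mathbb{C}P^n$, so Theorem \ref{thm:uniruled} implies Theorem \ref{thm:main}. More generally, $W$ is uniruled whenever it has a non-zero genus zero Gromov--Witten invariant with a point constraint in a non-zero homology class.
\end{example}

Bessa, Rocha and Torres \cite{BRT} proved that a compact component of a regular energy level is Anosov if all periodic orbits on its continuation are hyperbolic for all $C^2$-nearby Hamiltonians and all nearby energies. Together with Theorem \ref{thm:main} this gives the following.

\begin{cor}
Let $\Sigma$ be a compact component of a regular level of a smooth function $H$ on $\R^{2n}$, $n\geq3$. Then there are Hamiltonians arbitrarily $C^2$-close to $H$ for which the continuation of $\Sigma$ carries a non-hyperbolic periodic orbit.
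\end{cor}

The idea of the proof comes from Albers, Fuchs and Merry \cite{AFM}. They control holomorphic curves in a symplectization by a dynamical hypothesis, the absence of contractible Reeb orbits, in place of a geometric one, the existence of a filling. Their tool \cite[Sections 5 and 6]{AFM}, built on \cite{CM}, is the following. One counts the essential extrema of the height function and discards the levels where the topology changes or energy concentrates. What remains consists of long cylinders which follow closed orbits. No non-degeneracy is needed, but a bound on the Hofer energy is used throughout.

We let a dynamical hypothesis, hyperbolicity, replace the contact condition. We first find the cylinders without a bound on the Hofer energy. Their cross-sections are then pseudo-orbits of uncontrolled length. Hyperbolicity gives an isoperimetric inequality for these loops whose constant is independent of the length. This forces the energy to decay exponentially along the cylinders, and the bound on the Hofer energy follows (Theorem \ref{thm:compactness}).

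\begin{rem}
Stretching the neck along an arbitrary hypersurface is due to Fish and Hofer \cite{FH}. The fact that curves of low energy and bounded topology follow the flow, whatever their Hofer energy, appears in \cite{FH} and in the work of Cristofaro-Gardiner and Prasad \cite{CGP}. We give a direct proof of the version we need, with constants depending only on a $C^1$-bound for the almost complex structure. Shadowing was used to control Floer cylinders near hyperbolic sets by \c{C}ineli, Ginzburg and G\"urel \cite{CGG}.
\end{rem}

\section{Preliminaries}

Let $\Sigma$ be a closed connected manifold of dimension $2n-1$. Let $\omega$ be a closed $2$-form on $\Sigma$ whose kernel is spanned by a nowhere vanishing vector field $X_0$. Fix a metric on $\Sigma$ and a $1$-form $\lambda_0$ with $\lambda_0(X_0)=1$. We identify the symplectic vector bundle $N=T\Sigma/\R X_0$ with $\ker\lambda_0$.

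Closed orbits may be multiply covered, and their periods refer to $X_0$. For a closed orbit $\bar\gamma$, the map $(t,z)\mapsto\exp_{\bar\gamma(t)}z$, with $z\in\ker\lambda_0$ small, immerses a solid torus, the \emph{tube} around $\bar\gamma$. Its radius and the bounds on its derivatives can be chosen independently of $\bar\gamma$.

If $X_0$ is Anosov, then $N=N^s\oplus N^u$, where the continuous invariant subbundles $N^s$ and $N^u$ are exponentially contracted in forward and backward time respectively. The flow preserves $\omega$, so both are Lagrangian. All closed orbits are hyperbolic, and only finitely many have period below a given bound.

\begin{defn}
Let $a$ be the first coordinate on $\R\times\Sigma$. A smooth almost complex structure $J$ on $\R\times\Sigma$ is \emph{admissible} if $X:=J\partial_a$ is a positive multiple of $X_0$ which is independent of $a$, and the complex structure induced on
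$T(\R\times\Sigma)/\langle\partial_a,X\rangle=N$ is compatible with $\omega$. It is \emph{$K$-admissible} if moreover $\|J\|_{C^1}\leq K$ in the product metric.
\end{defn}

We do not require $J$ to be translation invariant. Unless stated otherwise, $c$ and $C$ denote positive constants which depend only on the data fixed above, on $K$, and on the energy bound $E$ when there is one.

Put $\lambda=-da\circ J$ and $\xi=\ker da\cap\ker\lambda$. Then $\lambda(\partial_a)=0$, $\lambda(X)=1$ and $J\xi=\xi$. We split tangent vectors as $v=v_1+v_2$, with $v_1\in\langle\partial_a,X\rangle$ and $v_2\in\xi$. Norms and areas refer to the metric $da^2+\lambda^2+\omega(\cdot,J\cdot)$, which is uniformly equivalent to the product metric.

Let $u=(a,f):Z\to\R\times\Sigma$ be $J$-holomorphic. In conformal coordinates $(x,\tau)$ put $q=|(\partial_xu)_2|$. Then
\begin{equation}\label{eq:basic}
u^*\lambda=a_x\,d\tau-a_\tau\,dx,\qquad u^*\omega=q^2\,dx\wedge d\tau,\qquad
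|\Delta a|\leq C(|\nabla a|\,q+q^2).
\end{equation}
The inequality holds because $u^*d\lambda=\Delta a\,dx\wedge d\tau$ and $d\lambda(\partial_a,X)=0$. The area density is $|\nabla a|^2+q^2$. For a regular value $s$ of $a$ and an interval $I$, define
\[
\ell(s)=\int_{a^{-1}(s)}u^*\lambda,\qquad \En(I)=\int_{a^{-1}(I)}u^*\omega.
\]
The \emph{slice} $a^{-1}(s)$ is oriented so that $u^*\lambda$ is positive on it. We call $\En(I)$ the \emph{$\omega$-energy} over $I$.

\begin{lem}\label{lem:growth}
Suppose $Z$ is compact, and $I$ is an interval of length at most $2$ which is disjoint from $a(\partial Z)$. Then $\area(a^{-1}(I))=\int_I\ell+\En(I)$, and for regular values $s,s'\in I$,
\[
\big|\sqrt{\ell(s)}-\sqrt{\ell(s')}\big|\leq C\sqrt{\En(I)}.
\]
\end{lem}

\begin{proof}
The first assertion is the coarea formula. Let $m$ be the supremum of $\ell$ over the regular values in $I$; it is finite by Stokes' theorem. By Stokes' theorem, \eqref{eq:basic} and the Cauchy--Schwarz inequality,
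\[
m\leq\ell(s)+\int_{a^{-1}(I)}|\Delta a|\leq\ell(s)+C\sqrt{m\,\En(I)}+C\En(I).
\]
Hence $\sqrt{\ell(s')}\leq\sqrt m\leq\sqrt{\ell(s)}+C\sqrt{\En(I)}$. Now exchange $s$ and $s'$.
\end{proof}

We also use the monotonicity lemma \cite{Si}. Its constant is uniform because on balls of a fixed size every $K$-admissible $J$ is uniformly tamed by a symplectic form with constant coefficients.

\begin{lem}\label{lem:mono}
Suppose a compact connected non-constant $J$-holomorphic curve passes through the centre of an open ball of radius $r\leq\frac12$ in the product metric, and its boundary misses the ball. Then its area in the ball is at least $cr^2$.
\end{lem}

\section{Stretching the neck}

In this section we state the compactness theorem and construct the curves to which it applies.

\begin{defn}
Let $L\geq10$. A $J$-holomorphic map $u=(a,f):Z\to[-L,L]\times\Sigma$ is \emph{$E$-bounded} if:
\begin{enumerate}
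\item $Z$ is compact of genus zero, possibly disconnected, $a(\partial Z)\subset\{\pm L\}$, and $u$ has no constant component;
\item $\int_Zu^*\omega\leq E$, and the area of $\{|a|\geq L-2\}$ is at most $E$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:compactness}
Suppose $X_0$ is Anosov. For all $K$ and $E$ there are $\ell_*$ and $T_*$ such that the following hold for every $K$-admissible $J$.
\begin{enumerate}
\item Every $E$-bounded curve satisfies $\ell(s)\leq\ell_*$ at all regular values $s\in(-L,L)$.
\item Suppose that a point $p$ lies on $E$-bounded curves $u_k$ with $L_k\to\infty$. Then $p$ lies on a non-constant proper $J$-holomorphic map $v:\dot S\to\R\times\Sigma$, where $\dot S$ is a sphere with finitely many punctures. It has finite $\omega$-energy. Near each puncture the slices are circles with $\ell\leq\ell_*$, and their projections to $\Sigma$ converge uniformly to a closed orbit of period at most $T_*$.
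\end{enumerate}
\end{thm}

Part (1) bounds the Hofer energy, since $\int u^*(\psi(a)\,da\wedge\lambda)=\int\psi\ell\leq\ell_*$ for every probability density $\psi$. The proof is deferred to Section \ref{sec:SFT}.

The next lemma shows that arbitrarily long necks are tame, whether or not the hypersurface is stable.

\begin{lem}\label{lem:neck}
Let $\Sigma\subset(W,\Omega)$ with $\omega=\Omega|_\Sigma$. For every $K$ there is $\kappa>0$ with the following property. For every $K$-admissible $J$ and all large $L$, there are an embedding $[-L,L]\times\Sigma\to W$ and a tame almost complex structure on $W$ which restricts to $J$, such that
\[
\Omega(v,Jv)\geq\tfrac12\omega(v,Jv)\ \text{ for }|a|\leq L,\qquad
\Omega(v,Jv)\geq\kappa|v|^2\ \text{ for }L-3\leq|a|\leq L.
\]
\end{lem}

\begin{proof}
On a collar of $\Sigma$ we have $\Omega=\omega+d(r\lambda_0)$. Substituting $r=\varphi(a)$, with $\varphi'>0$, gives
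$\Omega=\omega+\varphi'\,da\wedge\lambda_0+\varphi\,d\lambda_0$. Since $\lambda_0(X)\geq c$ and $d\lambda_0(v_1,Jv_1)=0$,
\[
\Omega(v,Jv)\geq|v_2|^2+\varphi'\big(c|v_1|^2-C|v_2|^2\big)-C|\varphi|\big(|v_1||v_2|+|v_2|^2\big).
\]
Fix these values of $c$ and $C$. If $C(\varphi'+|\varphi|)\leq\frac14$, it follows that
\begin{equation}\label{eq:tame}
\Omega(v,Jv)\geq\tfrac12|v_2|^2+(c\varphi'-C^2\varphi^2)|v_1|^2.
\end{equation}
Put $M=2C^2/c$. Choose $r_1>0$ smaller than the width of the collar, with $C(2Mr_1^2+r_1)\leq\frac14$ and $12Mr_1\leq1$. Let
\[
\varphi(a)=\delta\tan(M\delta a),
\]
where $\delta\in(0,\pi/2ML)$ is determined by $\varphi(L)=r_1$. Then $\varphi'=M(\varphi^2+\delta^2)$. For large $L$ we have $\delta\leq r_1$, so $\varphi'\leq2Mr_1^2$ and \eqref{eq:tame} applies. The coefficient of $|v_1|^2$ in it is at least $c\varphi'/2>0$. For $|a|\geq L-3$ we have $|\varphi|\geq r_1/2$, and hence $\varphi'\geq Mr_1^2/4$. This proves both estimates. Tame structures are sections of a bundle with contractible fibres, so $J$ extends to $W$.
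\end{proof}

To use standard Fredholm theory, we want the structure to be stable near the orbits which occur in Theorem \ref{thm:compactness}. Fix an $\omega$-compatible complex structure on $N$. Any $1$-form $\lambda$ on $\Sigma$ with $\lambda(X_0)>0$ then determines a translation invariant admissible structure $J_\lambda$, with $X=X_0/\lambda(X_0)$ and $\xi=\ker\lambda$.

\begin{lem}\label{lem:closed}
There is a constant $K_0$ such that for every finite set $\mathcal O$ of simple closed orbits there is a form $\lambda$ which is closed near $\mathcal O$, and for which $J_\lambda$ is $K_0$-admissible.
\end{lem}

\begin{proof}
In the tube around an orbit, the radial homotopy formula gives a $1$-form $\beta$ with $d\beta=d\lambda_0$, $|\beta|\leq C|z|$ and $\|\beta\|_{C^1}\leq C$. Here $C$ does not depend on the orbit. Let $\chi$ be a fixed cutoff function which equals $1$ near $0$. Near each orbit of $\mathcal O$, replace $\lambda_0$ by
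\[
\lambda=\lambda_0-\chi(|z|/\rho)\,\beta.
\]
Take $\rho$ so small that the supports lie in disjoint embedded tubes and $\lambda(X_0)\geq\frac12$. The $C^1$-norm of $\lambda$ is bounded independently of $\rho$ and $\mathcal O$, and hence so is that of $J_\lambda$.
\end{proof}

\section{Punctured spheres}

Assume that $X_0$ is Anosov. Fix $\mathcal O$ and $\lambda$ as in Lemma \ref{lem:closed}, and let $U$ be a neighbourhood of $\mathcal O$ on which $d\lambda=0$. Let $\mathcal J$ be the space of admissible structures which agree with $J_\lambda$ outside $(-1,1)\times\Sigma$.

By a \emph{punctured sphere} for $J\in\mathcal J$ we mean a non-constant proper $J$-holomorphic map from a sphere with $m\geq0$ punctures, such that each end lies in $\R\times U$ and has finite $\omega$-energy and bounded $\ell$, and its slices converge to a cover of an orbit in $\mathcal O$.

On $U$ the pair $(\omega,\lambda)$ is a stable Hamiltonian structure, $J_\lambda$ is adapted to it, and the ends have finite Hofer energy. We use the following standard facts; see \cite{HWZ} and \cite[Lectures 5--7 and 9]{We}. Their proofs use stability only along the ends, and allow any almost complex structure on the remaining compact part of the curve.
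\begin{enumerate}
\item Since the orbits are non-degenerate, the ends converge exponentially to cylinders over them.
\item Every punctured sphere is a branched cover of a simple one, whose injective points are open and dense.
\item Near a regular simple curve $v$, the moduli space is a manifold of dimension
\[
\operatorname{ind}v=(n-3)(2-m)+2c_1^\Phi(v^*N)+\sum_{+}\mu_{CZ}^\Phi(\gamma_i)-\sum_{-}\mu_{CZ}^\Phi(\gamma_i).
\]
The sums run over the positive and negative punctures, and $\Phi$ is a trivialization of $N$ along the asymptotic orbits $\gamma_i$.
\end{enumerate}

\begin{lem}\label{lem:index}
Every punctured sphere has $\operatorname{ind}v=(n-3)(2-m)$.
\end{lem}

\begin{proof}
Let $\mu^\Phi(\gamma)$ be the Maslov index of the loop of Lagrangian subspaces $N^s$ along a closed orbit $\gamma$. We claim that $\mu_{CZ}^\Phi(\gamma)=\mu^\Phi(\gamma)$. Both sides change in the same way with $\Phi$. Both are doubled on passing to the double cover, the left side because $\gamma$ is hyperbolic. We may therefore assume that $\Phi$ is given by a frame of $N^s$ and the dual frame of $N^u$. Then $\mu^\Phi(\gamma)=0$. The linearized flow is a path of matrices $\operatorname{diag}(B,(B^{T})^{-1})$ with hyperbolic endpoint, so its Conley--Zehnder index is also zero.

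By the claim, the last three terms in the index formula add up to the Maslov index of $v^*N$ with boundary condition $v^*N^s$. This vanishes, since $v^*N^s$ is defined over the whole surface.
\end{proof}

\begin{lem}\label{lem:generic}
If $n\geq3$, there are $J\in\mathcal J$ with $\|J-J_\lambda\|_{C^1}\leq1$ and a point $p\in(-1,1)\times\Sigma$ which lies on no punctured sphere.
\end{lem}

\begin{proof}
For every $J\in\mathcal J$, the surfaces $\R\times\{\text{orbit}\}$ are $J$-holomorphic. Suppose that a punctured sphere has $q=0$ on an open set. By unique continuation it lies in one of these surfaces. Its slices are then loops positively tangent to the orbit, so the orbit is closed. There are only countably many closed orbits, and the cylinders over them form a set of measure zero.

Any other simple punctured sphere $v$ which meets $(-1,1)\times\Sigma$ has an injective point $z$ there with $q(z)\neq0$. Tangent vectors to $\mathcal J$ are $J$-antilinear endomorphisms $Y$ which vanish on $\langle\partial_a,X\rangle$. The component $\xi\to\xi$ of $Y$ is symmetric, and the component $\xi\to\langle\partial_a,X\rangle$ is unrestricted. Since $\partial_xv(z)$ has non-zero $\xi$-component, $Y\partial_xv(z)$ can be any vector; for the symmetric part see \cite[Lemma 3.2.2]{MS}. This is the only property of the space of perturbations needed for surjectivity of the universal linearized operator \cite[Lecture 7]{We}. By the Sard--Smale theorem, all these curves are regular for some $J\in\mathcal J$ arbitrarily close to $J_\lambda$.

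After adding one marked point, they form countably many manifolds. By Lemma \ref{lem:index} these have dimension
\[
(n-3)(2-m)+2\leq2n-4.
\]
So the images of the evaluation maps have measure zero in $(-1,1)\times\Sigma$. Multiple covers contribute no further points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniruled}]
Suppose that $\Sigma\subset W$ is Anosov. We may assume that it is connected. The order of the following choices matters.

Let $K=K_0+1$, with $K_0$ from Lemma \ref{lem:closed}. Let $\kappa$ be given by Lemma \ref{lem:neck}, and put $E=\max\{2A,A/\kappa\}$. Let $T_*$ be given by Theorem \ref{thm:compactness} for $K$ and $E$. Let $\mathcal O$ be the set of simple closed orbits of period at most $T_*$. Choose $\lambda$ by Lemma \ref{lem:closed}, and then $J$ and $p$ by Lemma \ref{lem:generic}. Then $J$ is $K$-admissible.

For large $L$, insert the neck $[-L,L]\times\Sigma$ into $W$ by Lemma \ref{lem:neck}. There is a non-constant holomorphic sphere through $p$ of area at most $A$. Choose $L'\in(L-1,L)$ such that $\pm L'$ are regular values of its height function. By the two estimates of Lemma \ref{lem:neck}, the part of the sphere in $[-L',L']\times\Sigma$ is $E$-bounded. Letting $L\to\infty$, Theorem \ref{thm:compactness} gives a punctured sphere through $p$. This contradicts the choice of $p$.
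\end{proof}

\begin{rem}
The hypothesis $n\geq3$ enters only in the dimension count. For $n=2$ the index is $m-2$, so spheres with at least four punctures can pass through a generic point.
\end{rem}

\section{SFT compactness}\label{sec:SFT}

We now prove Theorem \ref{thm:compactness}. Let $u$ be $E$-bounded and let $0<\eta<\frac1{10}$. We call an integer $j\in[-L,L]$ \emph{$\eta$-good} if every component of $\{|a-j|\leq1\}$ lies in an annulus in $Z$ with conformal coordinates $(x,\tau)\in[-2,2]\times\R/T\Z$, in which
\begin{equation}\label{eq:good}
|a-j-x|+|\nabla a-(1,0)|+q\leq\eta.
\end{equation}
No upper bound on $T$ is imposed. The following proposition does not require hyperbolicity. It is proved in Section \ref{sec:last}.

\begin{prop}\label{prop:good}
The number of integers in $[-L,L]$ which are not $\eta$-good is bounded in terms of $K$, $E$ and $\eta$. The annuli can be chosen with $T\geq c$.
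\end{prop}

Hyperbolicity enters through the next lemma. An \emph{$\eta$-loop} is a smooth loop $\gamma$ in $\Sigma$, of any period, such that $\dot\gamma=X_0+w$ with $w\in\ker\lambda_0$ and $|w|\leq\eta$. The Anosov closing lemma \cite[Section 5.4]{FHa} implies the following: for every $\rho>0$ there is $\eta>0$ such that every $\eta$-loop, suitably reparametrized, stays within distance $\rho$ of a closed orbit.

\begin{lem}\label{lem:shadow}
Suppose $X_0$ is Anosov. There is $\eta_0>0$ with the following property. Let $\gamma_s$, $s\in I$, be a smooth family of $\eta_0$-loops over an interval. Then there is one closed orbit $\bar\gamma$, of period at most twice that of each $\gamma_s$, such that every $\gamma_s$ is the graph of a section $z_s$ in the tube around $\bar\gamma$, with $\sup|z_s|\leq C\sup|w_s|$. Moreover there is a smooth function $\Ac$ on $I$ with
\[
\Ac'(s)=\oint\omega(\partial_s\gamma_s,\dot\gamma_s)\,dt,\qquad
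|\Ac(s)|\leq C\oint|w_s|^2\,dt.
\]
The constants do not depend on the periods.
\end{lem}

\begin{proof}
Suppose that an $\eta_0$-loop $\gamma$ lifts to the tube of radius $\rho$ around a closed orbit, and winds around it once. If $\rho$ and $\eta_0$ are small, $\gamma$ is transverse to the normal discs. It is therefore a graph $t\mapsto z(t)$, and its parameter differs from $t$ by a change with derivative close to $1$.

Let $D$ be the first order operator on $\bar\gamma^*N$ whose local solutions are the orbits of the linearized flow $\Psi$. Taylor expansion of $X_0$ in the tube gives
\begin{equation}\label{eq:Dz}
|Dz|\leq C(|w|+|z|^2).
\end{equation}
Regard $z$ as a periodic section over $\R$. Since it is bounded,
\[
z(t)=\int_{-\infty}^t\Psi_{t-r}(Dz)^s(r)\,dr-\int_t^\infty\Psi_{t-r}(Dz)^u(r)\,dr,
\]
where the superscripts denote components in $N^s$ and $N^u$. Both kernels decay exponentially, uniformly in the orbit. Young's inequality on the circle gives $\|z\|_{L^p}\leq C\|Dz\|_{L^p}$ for $p=2,\infty$, with $C$ independent of the period. Fix $\rho$ so small that the quadratic term in \eqref{eq:Dz} can be absorbed. Then
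\begin{equation}\label{eq:z}
\|z\|_{L^p}+\|\dot z\|_{L^p}\leq C\|w\|_{L^p},\qquad p=2,\infty.
\end{equation}

Now take $\eta_0$ so small that $C\eta_0<\rho/2$, and that the closing lemma places every $\eta_0$-loop in a tube of radius $\rho$. Choose such a tube for one loop of the family, and lift the family to it. By \eqref{eq:z} with $p=\infty$, the lift never reaches radius $\rho/2$. It therefore exists over all of $I$.

Put $\Gamma_s(r,t)=\exp_{\bar\gamma(t)}(rz_s(t))$ for $0\leq r\leq1$, and let $\Ac(s)=\int\Gamma_s^*\omega$. The formula for $\Ac'$ follows from Stokes' theorem. We have $|\partial_r\Gamma_s|\leq C|z_s|$, and $\partial_t\Gamma_s$ differs from $X_0\in\ker\omega$ by at most $C(|z_s|+|\dot z_s|)$. Thus the bound on $\Ac$ follows from \eqref{eq:z} with $p=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compactness}]
Suppose $j$ is $\eta$-good. Then every $s\in[j-1,j+1]$ is a regular value. Parametrize each circle of $a^{-1}(s)$ so that $u^*\lambda=dt$. Its velocity is then $X+v_2$, with $|v_2|=q/|\nabla a|\leq2\eta$. Fix $\eta$, depending only on $K$, such that these circles become $\eta_0$-loops when parametrized by $\lambda_0$. The two parametrizations are uniformly comparable. By the coarea formula the $\omega$-energy per unit height is
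\[
e(s)=\int_{a^{-1}(s)}|v_2|^2\,dt,
\]
and the sum of $\oint|w|^2$ over the circles of the slice is at most $Ce(s)$.

\emph{Proof of (1).} For each integer $j$ let $\En_j$ be the $\omega$-energy over $[j-1,j+1]\cap(-L,L)$. We claim that
\begin{equation}\label{eq:sum}
\sum_j\sqrt{\En_j}\leq C.
\end{equation}
By Proposition \ref{prop:good}, the integers which are not good contribute at most $C$, and the good ones form at most $C$ runs of consecutive integers. Consider a run $j_1,\dots,j_2$, and put $I=[j_1-1,j_2+1]$. Over $I$ the curve consists of finitely many smooth families of $\eta_0$-loops. Adding up the functions of Lemma \ref{lem:shadow}, we obtain a function $\Ac$ on $I$ with
\[
\Ac'=e\geq0,\qquad|\Ac|\leq C\Ac'.
\]
Let $s\in I$ have distance $d\geq1$ from $\partial I$. If $\Ac(s)>0$, then $\Ac(s')\geq\Ac(s)\exp((s'-s)/C)$ for all $s'\geq s$. Integrating $\Ac'\geq\Ac/C$ over the last unit interval of $I$ gives
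\[
E\geq C^{-1}\Ac(s)\exp((d-1)/C).
\]
If $\Ac(s)<0$, argue in the same way towards the left end of $I$. In both cases $|\Ac(s)|\leq C\exp(-d/C)$. Hence $\En_j=\Ac(j+1)-\Ac(j-1)$ decays exponentially with the distance of $j$ from the ends of the run. Each run therefore contributes at most $C$, which proves \eqref{eq:sum}.

The area bound near the ends gives a regular value in $(L-1,L)$ at which $\ell\leq E$. Applying Lemma \ref{lem:growth} to successive overlapping intervals, we obtain
\[
\sqrt{\ell(s)}\leq\sqrt E+C\sum_j\sqrt{\En_j}\leq C
\]
at every regular value. This defines $\ell_*$.

\emph{Proof of (2).} Each $u_k$ has boundedly many integers which are not good. After passing to a subsequence, there is an integer $R>|a(p)|$ such that each $j$ with $|j|\geq R$ is good for all large $k$. The corresponding annuli have $c\leq T\leq2\ell_*$, and there are boundedly many of them at each level. By \eqref{eq:good} and elliptic regularity, a further subsequence converges smoothly on compact parts of $\{|a|\geq R\}$ to finitely many half-cylinders. These still satisfy \eqref{eq:good}.

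The parts of $u_k$ in $\{|a|\leq R+2\}$ have genus zero, and by (1) and Lemma \ref{lem:growth} they have bounded area. We apply Fish's target-local compactness theorem \cite[Theorem A]{Fi}. It states that a sequence of compact holomorphic curves without constant components, of bounded area and genus, whose boundaries lie in the boundary of a compact almost Hermitian manifold, has a subsequence which Gromov converges after an arbitrarily thin collar of that boundary is removed. On the overlap with the half-cylinders the convergence is smooth, so the two limits fit together. They form a proper nodal curve with finitely many irreducible components, all of genus zero, and with $\omega$-energy at most $E$. By Lemma \ref{lem:mono}, some non-constant component $v$ passes through $p$.

Each end of $v$ contains infinitely many disjoint essential annuli of modulus at least $c$, so it is conformally a punctured disc. The $\omega$-energy is finite, and the derivatives of $v$ are uniformly H\"older continuous in the coordinates of \eqref{eq:good} (see \eqref{eq:laplace} below). Hence $q\to0$ uniformly along the end. By Lemma \ref{lem:shadow}, its slices converge uniformly to a single closed orbit, of period at most $T_*:=C\ell_*$.
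\end{proof}

\section{Proof of Proposition \ref{prop:good}}\label{sec:last}

As in \cite{AFM,CM}, we begin by counting essential extrema. Here there is no maximum principle, so both maxima and minima occur, and the count must use only the $\omega$-energy.

Discard the components of $Z$ contained in $\{|a|\geq L-1\}$. Cap off the boundary circles of the others by discs, and extend $a$ over each disc as a constant. This gives a union of spheres $\widehat Z$ with a continuous function $a$.

A \emph{peak} is a component of a set $\{a\geq m-1\}\subset\widehat Z$ on which the maximum of $a$ equals $m$. Distinct peaks are disjoint: if two of them meet, the one with the larger value of $m$ lies in the other, so the two values agree. A \emph{trough} is a peak of $-a$. In each peak and each trough, mark one point at which the extremum is attained. Every sphere of $\widehat Z$ contains a marked point.

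\begin{lem}\label{lem:marks}
There are at most $C$ marked points. If $F\subset\widehat Z$ is a compact connected subsurface with non-empty boundary and without marked points, then
\begin{equation}\label{eq:max}
\min_{\partial F}a-1\leq a\leq\max_{\partial F}a+1\qquad\text{on }F.
\end{equation}
\end{lem}

\begin{proof}
By symmetry it suffices to count peaks. A peak with $m=L$ is not a whole sphere, because such components were discarded. It therefore crosses $\{L-1\leq a\leq L\}$, and has area at least $c$ there by Lemma \ref{lem:mono}. So there are at most $E/c$ such peaks.

Let $P$ be a peak with $m<L$. Then $m-1>-L$, again because of the discarded components, and so $P$ misses $\partial Z$. Choose a regular value $s\in(m-1,m-\frac34)$. Apply Lemma \ref{lem:growth} to the curve $P\cap\{a\geq s\}$ and the interval $(s,s+2)$. Its slices above level $m$ are empty, so
\[
\area(P\cap\{a>s\})\leq C\int_Pu^*\omega.
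\]
Lemma \ref{lem:mono}, applied at a maximum point, bounds the left side below by $c$. Thus each such peak has $\omega$-energy at least $c$, and the count follows.

Finally, suppose that $m=\max_Fa$ exceeds $\max_{\partial F}a+1$. Then the component of $\{a\geq m-1\}$ through a maximum point lies in $F$. It is a peak, so it contains a marked point. The lower bound in \eqref{eq:max} is proved in the same way.
\end{proof}

For each integer $j$ with $|j|\leq L-7$, choose regular values $s_j^\pm$ within $\frac1{10}$ of $j\pm4$.

\begin{lem}\label{lem:annuli}
For all but at most $C$ of these integers $j$, every component of $\{|a-j|\leq1\}$ lies in an annulus $V\subset Z$ without marked points, which has one boundary circle on each of the levels $s_j^-$ and $s_j^+$.
\end{lem}

\begin{proof}
Exclude the integers $j$ within distance $6$ of the level of a marked point. Let $Q$ be a component of $\{s_j^-\leq a\leq s_j^+\}$ which meets $\{|a-j|\leq1\}$. The complement of $Q$ in its sphere is a union of discs. Add to $Q$ those discs which contain no marked point, and call the result $V$. By \eqref{eq:max} we have $|a-j|<5.1$ on $V$. Thus $V\subset Z$, and $V$ contains no marked point. In particular it has non-empty boundary.

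By \eqref{eq:max} again, the boundary circles of $V$ cannot all lie on the same level. So either $V$ is an annulus of the required kind, or it has at least three complementary discs, each containing a marked point. Call $j$ \emph{branching} if the second case occurs for some $Q$.

Choose one such $V$ for each branching $j$ in a fixed residue class modulo $11$. These surfaces are disjoint. Their boundary circles cut $\widehat Z$ into pieces whose adjacency graph is a forest. The chosen surfaces are vertices of valence at least three, and each leaf is a disc containing a marked point. A finite forest has at least as many leaves as vertices of valence at least three. So Lemma \ref{lem:marks} bounds the number of branching integers.
\end{proof}

The last lemma describes such an annulus when its $\omega$-energy is small. It is essential that the estimate is uniform in the circumference.

\begin{lem}\label{lem:flat}
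For every $\eta>0$ there is $\varepsilon=\varepsilon(K,\eta)>0$ with the following property. Let $u$ be a $J$-holomorphic annulus $V$ whose two boundary circles lie on levels $s^-$ and $s^+$, where $h=s^+-s^-\in[7,9]$. Suppose that $s^--1\leq a\leq s^++1$ and $\int_Vu^*\omega\leq\varepsilon$. Identify $V$ conformally with $[0,h]\times\R/T\Z$, so that $a=s^-$ on $\{x=0\}$, and put $b=a-s^--x$. Then $T\geq c$, and
\[
|b|+|\nabla b|+q\leq\eta\qquad\text{for }1\leq x\leq h-1.
\]
\end{lem}

\begin{proof}
The function $b$ vanishes on $\partial V$ and satisfies $|b|\leq10$. By \eqref{eq:basic},
\[
|\Delta b|\leq C\big((1+|\nabla b|)q+q^2\big).
\]
Multiply $\Delta b$ by $\psi(\tau)^2b$, integrate by parts, and absorb the terms containing $|\nabla b|$. This gives
\begin{equation}\label{eq:cacc}
\int\psi^2|\nabla b|^2\leq C\int(\psi^2+\psi'^2)+C\int\psi^2q^2.
\end{equation}
The inequality holds on $V$ with $\psi=1$, and on the universal cover $[0,h]\times\R$ with $\psi$ compactly supported. The first choice gives $\area(V)\leq C(T+\varepsilon)$. Lemma \ref{lem:mono}, applied at a point of the middle level, gives $\area(V)\geq c$. Hence $T\geq c$ when $\varepsilon$ is small.

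Suppose that the remaining assertion fails along a sequence $u_k$, with $K$-admissible structures $J_k$ and $\varepsilon_k\to0$. Lift to the universal cover. After translations, we may assume that $s^-=0$, that the assertion fails at a point with $\tau=0$, and that $h_k\to h$. Since $T_k\geq c$, we have $\int q_k^2\to0$ on bounded sets. By \eqref{eq:cacc}, the functions $b_k$ are bounded in $W^{1,2}$ on bounded sets, up to the boundary of the strip.

Differentiating the Cauchy--Riemann equation in a chart gives
\begin{equation}\label{eq:laplace}
|\Delta u_k|\leq C|du_k|^2,
\end{equation}
where $C$ involves only the $C^1$-norm of $J_k$. Local gradient bounds thus give local $C^{1,\alpha}$-bounds, and hence $C^1$-convergence of a subsequence. For any such subsequence $q_k\to0$ locally uniformly, and by \eqref{eq:basic} the limit of the height functions is harmonic.

We claim that $du_k$ is bounded on compact subsets of the open strip. If not, rescale at suitable points where the gradient blows up, as in \cite{Ho}. This gives maps on discs exhausting $\mathbb C$, with bounded gradients and with gradient of norm one at the origin. Their $\omega$-energies tend to zero and their height functions are bounded. The limiting height function is bounded and harmonic on $\mathbb C$, so it is constant. Then both $\nabla a$ and $q$ tend to zero at the origin, which contradicts the normalization.

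So a subsequence of $b_k$ converges in $C^1_{\mathrm{loc}}$ to a bounded harmonic function $b$ on $(0,h)\times\R$, and $q_k\to0$ locally uniformly. The $W^{1,2}$-bound and the boundary condition imply that for every $R$,
\[
\int_{-R}^Rb(x,\tau)^2\,d\tau\leq C_R\min\{x,h-x\}.
\]
A bounded harmonic function on a strip is the Poisson integral of its boundary values, and these vanish by the last estimate. Hence $b=0$. This contradicts the failure of the assertion at $\tau=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:good}]
Let $\varepsilon$ be given by Lemma \ref{lem:flat}. Exclude the integers with $|j|>L-7$, the exceptions in Lemma \ref{lem:annuli}, and the integers for which $\En([j-6,j+6])>\varepsilon$. The number excluded is at most $C+13E/\varepsilon$.

For any remaining $j$, let $V$ be an annulus given by Lemma \ref{lem:annuli}. By \eqref{eq:max}, Lemma \ref{lem:flat} applies to $V$. On the circle $\{x=1\}$ we have $a\leq s_j^-+1+\eta$. Applying \eqref{eq:max} to the subannulus $\{x\leq1\}$ gives
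\[
a\leq s_j^-+2+\eta<j-1\qquad\text{on }\{x\leq1\}.
\]
Similarly $a>j+1$ on $\{x\geq h-1\}$. Thus all points of $V$ with $|a-j|\leq1$ lie in the region covered by Lemma \ref{lem:flat}. Replacing $x$ by $x+s_j^--j$ gives the coordinates required in \eqref{eq:good}. Hence $j$ is $\eta$-good.
\end{proof}

\end{document}
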